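\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mM}{\mathsf{M}}
\newcommand{\mT}{\mathsf{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\uS}{\underline{S}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\convdis}{\xrightarrow{\ d\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Geometry of large Boltzmann maps on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the scaling limits of random bipartite maps on a closed orientable surface of any genus, for arbitrary prescribed face degrees and hence for arbitrary Boltzmann face weights. The limit is an explicit quotient of a labelled looptree, and depends on the degrees only through the relative sizes of the largest faces. In particular, the Brownian surfaces are universal, and the stable carpets and gaskets have analogues in every genus. The same method shows that uniform bipartite quadrangulations of every closed non-orientable surface converge, which yields the non-orientable Brownian surfaces.
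\end{abstract}

\maketitle

\section{Introduction}

A map is a finite graph drawn on a closed surface in such a way that every face is a disc. It is a quadrangulation if all faces have degree four. Given a weight for each possible face degree, a Boltzmann map of a given size is sampled with probability proportional to the product of the weights of its faces. One would like to know the phase diagram of this model, that is, which shapes a large map can take and how the weights select among them.

For outerplanar maps, Stef\'ansson and Stufler~\cite{SS} showed that varying the weights takes the limit from the Brownian tree found by Caraceni~\cite{Car}, through the stable looptrees of Curien and Kortchemski~\cite{CK}, to a circle. See also~\cite{St} for further phase transitions of planar maps. For unrestricted maps a looptree is still present, but it carries random labels and the limit is expected to be a quotient of it. Proving this is the hard part of the subject. On the sphere it was done by Le Gall~\cite{LG13} and Miermont~\cite{Mi13} in the Brownian regime, and by Curien, Miermont and Riera~\cite{CMR} in the stable regime of~\cite{LGM}. The regime with one giant face was treated in~\cite{JS}. For planar maps with prescribed degrees, Marzouk identified the limit when no inner face is large~\cite{Ma22}, and obtained subsequential limits in general~\cite{Ma24}; see also~\cite{BR,KM}.

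Much less is known on other surfaces. Bettinelli and Miermont~\cite{BM} proved that uniform quadrangulations of an orientable surface, possibly with boundary, converge to a Brownian surface. They cut the surface into pieces that can be compared with planar Brownian objects. On non-orientable surfaces, Chapuy and Do{\l}\k{e}ga~\cite{CD} obtained subsequential limits for quadrangulations. To our knowledge, uniqueness of the limit has remained open there, as it has for general face weights in positive genus.

Our main result gives the full phase diagram of bipartite maps on every closed orientable surface, with no regularity assumption on the face degrees. Our second result is the convergence of quadrangulations on every closed non-orientable surface. We do not treat non-bipartite maps, or other face degrees on non-orientable surfaces. The proofs use none of the uniqueness theorems above.

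The outline is that of~\cite{LG13,Mi13}: we show that a geodesic between two random vertices consists almost entirely of pieces of geodesics towards a third. The new step is to count, in the discrete map, the points at which the distance to the third vertex changes from decreasing to increasing. In the multi-source encoding introduced by Miermont~\cite{Mi09}, such a point is a vertex where three paths meet. The labels on these paths are symmetric random walks. A geodesic admits no shortcut, which constrains these walks, and the cost of the constraints can be bounded uniformly over all step distributions. The remainder of the map, including its topology, is handled by a power counting argument. Neither step needs self-similarity or a reference object in the continuum.

\section{Notation}

\subsection{Maps with prescribed face degrees}

We fix a closed connected surface $\Sigma$ with Euler characteristic $2-r$. If it is orientable, we orient it, and $r=2g$ is twice its genus. Given a list $m_1\ge\dots\ge m_N$ of positive integers, let $\mM$ be uniform among the rooted bipartite maps on $\Sigma$ with face degrees $2m_1,\dots,2m_N$. We write $d$ for its graph distance and $\mu$ for the uniform law on its vertices, and set
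\[
E=\sum_i m_i,\qquad n=E-N,\qquad \sigma^2=\sum_i m_i(m_i-1),\qquad L=\sqrt{2\sigma},\qquad H=\frac n\sigma,\qquad \bar m=\frac{\sigma^2}{n}.
\]
The map has $E$ edges and $n+2-r$ vertices. As $2n\le\sigma^2\le n(n+1)$, the number of vertices tends to infinity if and only if $\sigma$ does. All limits are taken along a sequence of lists, whose index we suppress, such that
\begin{equation}\label{eq:hyp}
\sigma\to\infty\qquad\text{and}\qquad m_i/\sigma\to\theta_i\quad\text{for all } i\ge1 .
\end{equation}
The limit $\theta$ lies in the set $\Theta=\{\theta_1\ge\theta_2\ge\dots\ge0:\ \sum_i\theta_i^2\le1\}$, which is compact in the product topology. Every sequence with $\sigma\to\infty$ has a subsequence satisfying~\eqref{eq:hyp}.

When counting unrooted objects we number the faces and divide by the number of automorphisms. Faces of degree two can be collapsed without changing $n$, $\sigma$ or the distances, and the number of ways to put them back depends only on the list. So in the proofs we assume $m_i\ge2$.

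The constants $c,C>0$ may change from line to line but not along the sequence, and estimates are meant far enough along it. We write $O(\omega^\infty)$ for a quantity that is $O(\omega^p)$ for every $p$ as $\omega\to0$.

\subsection{Mobiles and looptrees}

A \emph{mobile} is a map with black and white vertices in which every edge joins the two colours, and the black vertex $i$ has degree $m_i$. By a corner we always mean a corner at a white vertex. A \emph{labelling} assigns integers $\ell$ to the white vertices, up to a common shift, so that going clockwise around a black vertex each step decreases the label by at most one. If all $m_i=2$, this makes sense without an orientation. Joining consecutive neighbours of each black vertex gives the \emph{loop graph} of the mobile. For a plane tree it is a looptree.

The labels around a black vertex of degree $m$ form one of $\binom{2m-1}{m}$ bridges $b_0=0,b_1,\dots,b_m=0$. A uniform one is a random walk with step law $2^{-x-2}$, $x\ge-1$, conditioned to end at $0$. By the local limit theorem, each half has bounded density with respect to the free walk, so $\EE\max_j|b_j|^p\le C_pm^{p/2}$. The variable $b_j$ is centred and log-concave, with variance $2j(m-j)/(m+1)$. We recall that log-concavity on $\mathbb Z$ is preserved by convolution, and that a centred log-concave mass function $f$ with variance $v$ satisfies
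\begin{equation}\label{eq:lc}
f(x)\le C(1+v)^{-1/2}\exp\bigl(-c|x|/\sqrt{1+v}\bigr).
\end{equation}

Let $c_0,\dots,c_E=c_0$ be the corners of a rooted plane tree mobile in contour order, with $\ell(c_0)=0$. Its {\L}ukasiewicz path starts at $W_0=0$. If the contour meets a new black vertex, of degree $m$, right after $c_i$, then $W_{i+1}-W_i=m-1$. Otherwise $W_{i+1}-W_i=-1$ and we call $i$ \emph{blank}. Each of the $n+1$ white vertices has one blank index, its last. For $i<j$,
\begin{equation}\label{eq:same}
c_i,c_j\text{ belong to the same vertex}\iff W_i=W_j=\min\nolimits_{[i,j]}W .
\end{equation}
For a uniform tree, the increments of $W$ are a cyclic shift of a uniformly permuted list. Hence the blank indices are asymptotically equidistributed, and all moments of $\max W/\sigma$ are bounded.

Put $\theta_0^2=1-\sum_{i\ge1}\theta_i^2$. From a Brownian bridge $B$ and independent uniform variables $U_i$ form the process $\theta_0B_t+\sum_i\theta_i(\one_{U_i\le t}-t)$, and shift it cyclically to start at its infimum. The result $X$ has no negative jumps, $X_{0-}=X_1=0$, and $X_{t-}>0$ for $0<t<1$. For $s\le t$ let $x_s^t=(\inf_{[s,t]}X-X_{s-})^+$ and $J_s=X_s-X_{s-}$. Given $X$, define the centred Gaussian process
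\[
Z_t=3^{-1/2}Z'_t+\sum_{s\le t,\ J_s>0}\sqrt{J_s}\,B^{(s)}(x_s^t/J_s).
\]
Here the $B^{(s)}$ are independent Brownian bridges, and $Z'$ is the head of an independent Brownian snake driven by the continuous function $X_t-\sum_{s\le t}x_s^t$.

\begin{theorem}[{Marzouk \cite[Sec.~5--7]{Ma24}}]\label{te:mar}
Under \eqref{eq:hyp}, the uniform labelled rooted plane tree mobile satisfies
\[
\bigl(W_{\lfloor Et\rfloor}/\sigma,\ \ell(c_{\lfloor Et\rfloor})/L\bigr)_{t}\convdis(X,Z),
\]
in the Skorokhod topology for the first coordinate and the uniform topology for the second. Almost surely $Z$ is H\"older continuous with every exponent less than $1/4$.
\end{theorem}

We extend the first coordinate by zero to $[-1,0)$, to allow for a jump of $X$ at time $0$. For $s<t$ we write $s\approx t$ if
\[
X_{t-}=\inf\nolimits_{(s,t)}X\in\{X_{s-},X_s\},
\]
and we make this relation reflexive and symmetric.

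\subsection{The limit spaces}\label{sec:limit}

A \emph{marking} of $X$ consists of times $t_1<\dots<t_r$, levels $0<y_j<X_{t_j}$ and $r$ signs. The signs are all $+$ if $\Sigma$ is orientable, and not all $+$ otherwise. Let $t_j'=\inf\{t>t_j:X_t<y_j\}$. Cut the circle $[0,1]/\{0=1\}$ at these $2r$ times and reconnect it as follows. For sign $+$, join $t_j-$ to $t_j'+$ and $t_j'-$ to $t_j+$. For sign $-$, join $t_j-$ to $t_j'-$ and $t_j+$ to $t_j'+$. The marking is \emph{admissible} if the result is a single circle, which we call the \emph{contour}.

Let $\nu$ be the law of $(X,Z)$ times Lebesgue measure on admissible markings, summed over the signs. Put $\Delta=(Z_{t_j}-Z_{t_j'})_{j\le r}$, let $\Gamma$ be its covariance matrix given $X$ and the marking, and set
\[
c_\Sigma(\theta)=\int\det(2\pi\Gamma)^{-1/2}\,d\nu .
\]
We will see that $0<c_\Sigma(\theta)<\infty$. Under the law $\PP^\Sigma_\theta$, sample $X$ and the marking from $c_\Sigma(\theta)^{-1}\det(2\pi\Gamma)^{-1/2}d\nu$, and then sample $Z$ conditioned on $\Delta=0$. Let $D^*$ be the largest pseudo-metric on $[0,1]$ such that
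\begin{enumerate}
\item $D^*(s,t)=0$ if $s\approx t$ or $(s,t)=(t_j,t_j')$;
\item $D^*(s,t)\le Z_s+Z_t-2\min_IZ$ for each arc $I$ of the contour with ends $s$ and $t$.
\end{enumerate}
It is continuous. We let $\cS^\Sigma_\theta$ be the compact metric space $([0,1]/\{D^*=0\},D^*)$, equipped with the image of Lebesgue measure.

\section{The phase diagram}

Convergence of spaces is always in the Gromov--Hausdorff--Prokhorov sense; see~\cite[Sec.~6]{Mi09}.

\subsection{Arbitrary face degrees}

\begin{theorem}\label{te:main}
Let $\Sigma$ be orientable of genus $g$, and assume \eqref{eq:hyp}. Then
\[
(\mM,(2\sigma)^{-1/2}d,\mu)\convdis\cS^\Sigma_\theta .
\]
The number of rooted bipartite maps on $\Sigma$ with the given degrees is asymptotic to $c_\Sigma(\theta)\,(n^2\sigma/2)^g$ times the number of planar ones.
\end{theorem}

A Boltzmann map is uniform once its face degrees are given. So the next statement applies to every weight sequence, even one that varies with the size, and to any conditioning on the numbers of vertices, edges and faces.

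\begin{corollary}\label{co:all}
Let $\Sigma$ be orientable. Both $c_\Sigma(\theta)$ and the law of $\cS^\Sigma_\theta$ are continuous in $\theta\in\Theta$. Consider random bipartite maps on $\Sigma$ that are uniform given their face degrees, and whose number of vertices tends to infinity in probability. After division of distances by $\sqrt{2\sigma}$, their limit points in law are exactly the mixtures $\cS^\Sigma_\theta$ in which $\theta$ is a limit point in law of $((m_i-1)/\sigma)_{i\ge1}$.
\end{corollary}

\begin{remark}\upshape
Taking quadrangulations shows that $\cS^\Sigma_0$ is a multiple of the Brownian surface of~\cite{BM}. This surface is therefore the limit whenever $m_1=o(\sigma)$. At the other extreme, taking $N=1$ shows that $\theta=(1,0,0,\dots)$ gives the limit of one-face maps.
\end{remark}

\subsection{The stable and Brownian regimes}

Give weight $q_k\ge0$ to each face of degree $2k$. Suppose that for some $a,b>0$ the numbers $\pi_0=a$ and $\pi_k=ab^k\binom{2k-1}{k}q_k$ form a probability law with mean one, in the domain of attraction of a stable law of index $\alpha\in(1,2]$. Let $b_E$ be the norming constant for sums of $E$ terms.

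\begin{corollary}\label{co:stable}
For every $g\ge1$, the Boltzmann map of genus $g$ with $E$ edges, with distances divided by $\sqrt{2b_E}$, converges in law as $E\to\infty$ along the possible sizes. The limit is $\sqrt{\varsigma}\,\cS^\Sigma_\theta$. Here $\varsigma^2$ is the quadratic variation and $\varsigma\theta$ is the sequence of ranked jumps of the $\alpha$-stable bridge, whose law is biased by $\varsigma^gc_\Sigma(\theta)$.
\end{corollary}

For $\alpha=2$ this is the Brownian surface. For $\alpha<2$ it is the genus $g$ analogue of the stable carpet or gasket of~\cite{CMR}.

\subsection{Non-orientable surfaces}

\begin{theorem}\label{te:non}
Let $\Sigma$ be non-orientable and let $\mM$ be a uniform rooted bipartite quadrangulation of $\Sigma$ with $N$ faces. Then, as $N\to\infty$,
\[
(\mM,(8N)^{-1/4}d,\mu)\convdis\cS^\Sigma_0 .
\]
\end{theorem}

Sections~\ref{sec:comb} and~\ref{sec:proofs} are written for both theorems. Two arguments there need an orientation, and Section~\ref{sec:non} supplies their replacements.

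\section{Tree-like representations}\label{sec:comb}

\subsection{Maps and mobiles}

Call a map \emph{suitably labelled} if its vertices carry integers that differ by exactly one along each edge. For orientable surfaces, the following is the bijection of Bouttier, Fusy and Guitter~\cite{BFG}, which extends~\cite{BDG,Mi09}. For non-orientable quadrangulations it is proved in Section~\ref{sec:non}.

\begin{lemma}\label{le:bij}
The counting measures on suitably labelled maps and on labelled mobiles on $\Sigma$ can be coupled as follows.
\begin{enumerate}
\item The white vertices are the vertices of the map that are not local minima. Each face of the mobile contains one local minimum, its \emph{source}.
\item Each edge of the map lies in a face of the mobile, and each corner emits exactly one descending edge.
\item Let $c$ be a corner with label $h$. Its edge ends at the source if $h$ is the least label on the contour of the face. Otherwise it ends at one of the two corners bounding the maximal contour interval around $c$ with labels at least $h$, and this end is the same for all corners labelled $h$ in the interval.
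\end{enumerate}
\end{lemma}

Following these edges from corner to corner for some number of steps gives a \emph{canonical path}. In the orientable case it obeys a local rule: on reaching a vertex, turn in a fixed direction and take the first descending edge. If a contour interval from $c$ to $c'$ has minimal label $h$, then the canonical paths from all its corners pass through one vertex labelled $h-1$. In particular
\begin{equation}\label{eq:dcirc}
d(c,c')\le\ell(c)+\ell(c')-2h+2 .
\end{equation}
We will use labels $\ell=\min_i\ell_i$, where $\ell_i$ is the distance to a vertex $x_i$ plus a constant. Only the $x_i$ can be local minima. If $x_i$ is a source with $\ell(x_i)=\ell_i(x_i)$, then canonical paths show that $\ell=\ell_i$ at all vertices of its face, which we call face $i$.

\subsection{Skeletons}\label{sec:skel}

We use a variant of the scheme decomposition of~\cite{CMS}. Consider a mobile with $\rho\ge1$ independent cycles; if it has $j$ faces then $\rho=r+j-1$. Repeatedly removing leaves gives its \emph{core}. Its \emph{skeleton} is the core together with all edges at black core vertices. If $A$ is the set of these black vertices, the skeleton has $s=\sum_{i\in A}m_i$ corners, and the mobile is obtained by grafting a possibly empty tree in each.

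Match each corner of the skeleton with one of the two edges bounding it, so that the black vertex $i$ owns $m_i$ corners. The \emph{depth} of a corner is its label minus the least label in the tree grafted there. The \emph{reach} of $i\in A$ is the range of the labels around $i$ plus the largest depth of a corner that it owns.

\begin{lemma}\label{le:forest}
There are $s(E-1)!/(n+|A|)!$ ways to graft the remaining black vertices onto a skeleton. Choose one uniformly and give these vertices independent uniform bridges. Then there is a uniformly distributed random corner $c_*$ such that, given $c_*$, the depths of the other corners are stochastically dominated by independent copies of a variable $Y$ with
\[
\PP(Y\ge k)=\min(1,K_0/k^2),\qquad k\ge1,
\]
where $K_0$ is an absolute constant.
\end{lemma}

\begin{proof}
A corner is either empty, or receives a first black vertex $i$, which leaves $m_i$ corners to be filled. So graftings are plane forests with $s$ roots and $E$ nodes, of which $n+|A|$ are leaves and the others are numbered. The cycle lemma gives their number.

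Mark a uniform leaf and let $c_*$ be the root of its tree. Explore the other trees one after the other. Suppose that $T$ nodes are unexplored, $l$ of them leaves, and that $w\ge2$ corners are pending, including $c_*$. By the same count, there are $(T-1)!/(l-1)!$ completions with the marked leaf above $c_*$. Hence the next node is any given unused black vertex with probability $1/(T-1)$. Its number of children has mean $(T-w)/(T-1)\le1$.

Let $u(y)=K_0/y^2$ for $y\ge\sqrt{K_0}$, and $u(y)=1$ otherwise. We claim that for large $K_0$, all $y$ and all $m\ge2$,
\begin{equation}\label{eq:KO}
\EE\prod_{j=1}^m\bigl(1-u(y+b_j)\bigr)\ge1-mu(y).
\end{equation}
We may assume that $z:=mu(y)<1$, so that $m/y^2=z/K_0$. The event $G=\{\max_j|b_j|\le y/4\}$ fails with probability at most $Cz^2/K_0^2$. On $G$, the numbers $u_j=u(y+b_j)$ satisfy
\[
u(y)/2\le u_j\le u(y)\bigl(1-2b_j/y+Cb_j^2/y^2\bigr).
\]
Since $\prod(1-u_j)-1+\sum u_j$ increases in each $u_j\in[0,1]$, it is at least $cz^2$ on $G$. Also $|\EE[b_j;G]|=|\EE[b_j;G^c]|\le Cm/y$. Thus the left side of \eqref{eq:KO} is at least $1-z+(c-C/K_0)z^2$, which proves the claim.

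Give the root of the current tree the label $k$, and consider the product of $1-u(\text{label})$ over its pending corners, stopped when it vanishes. By \eqref{eq:KO} and the bound on the mean, this is a submartingale. It ends at $0$ or $1$, and at $0$ if the depth is at least $k$. So, given the earlier trees, this event has probability at most $u(k)$.
\end{proof}

Choose a black vertex of the skeleton as its \emph{root}, and possibly designate one or two white core vertices. These, and the vertices of core degree at least three, are the \emph{nodes}. They cut the core into \emph{chains}, whose inner black vertices are \emph{links}. Nodes and chains form a multigraph, the \emph{scheme}. For given $\rho$ there are finitely many schemes.

A chain with $h\ge0$ links has $h+1$ white vertices. We write $S_0=0,S_1,\dots,S_h$ for their labels relative to the first, $\xi_i=S_i-S_{i-1}$, and $R_i$ for the reach of the $i$th link. On either side of the chain, the contour between the white vertices $0$ and $i$ has relative labels at least
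\[
\uS_i=\min_{1\le j\le i}(S_{j-1}-R_j).
\]

Now give the black vertices of a skeleton independent uniform bridges, and give its corners independent depths distributed as $Y$. The skeleton is \emph{closed} if the bridges fit together into a labelling. For a family of rooted skeletons, each with an event $\cE$, define
\[
\wt=\sum m_{\mathrm{root}}\,n^{-|A|}\,\PP(\text{closed},\ \cE),\qquad\qquad \cN=\frac{(E-1)!}{n!}\prod_{i=1}^N\binom{2m_i-1}{m_i}.
\]
Suppose that, for each choice of root, a property of labelled mobiles implies an event $\cE$ that is increasing in the reaches and does not involve the reach of the root. Taking the owner of $c_*$ as the root in Lemma~\ref{le:forest}, we get
\begin{equation}\label{eq:count}
\#\{\text{labelled mobiles with the property}\}\le\cN\cdot\wt .
\end{equation}

A vertex $i$ can be inserted as a link in $m_i-1$ ways, so it contributes $p_i=(m_i-1)/n$ to $\wt$. These numbers sum to one. A \emph{free link} has size $m=m_i$ with probability $p_i$, a uniform bridge, a uniform exit position $j\in\{1,\dots,m-1\}$ and increment $\xi=b_j$. We have $\EE m=\bar m=\sigma/H$ and $m\le C\sigma$. Given $m$, the pairs $(\xi,R)$ and $(-\xi,R)$ have the same law, $|\xi|\le R$, and
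\begin{equation}\label{eq:link}
\EE[\xi^2\mid m]=m/3,\qquad \EE[\xi^4\mid m]\le Cm^2,\qquad \PP(R\ge x\mid m)\le Cm/x^2 .
\end{equation}
For $h$ independent free links, let $s_h$ be their total size and $V_h$ the variance of $S_h$ given sizes and exit positions. The average of $(j(m-j)/m^2)^{-\kappa}$ over $j$ is bounded for $\kappa\le3/4$. So Jensen's inequality and \eqref{eq:lc} give, for $x\ge0$ and $0<\kappa\le3/4$,
\begin{equation}\label{eq:anti}
\EE[(x+V_h)^{-\kappa}\mid\text{sizes}]\le C(x+s_h)^{-\kappa},\qquad \sup_y\PP(S_h=y\mid\text{sizes})\le Cs_h^{-1/2}.
\end{equation}
In particular $\PP(S_h\ge0)\le\frac12+Ch^{-1/2}$, and the Sparre Andersen identity~\cite[Sec.~XII.7]{Fe} yields
\begin{equation}\label{eq:SA}
\PP(S_1,\dots,S_h\ge0)\le C(1+h)^{-1/2}.
\end{equation}

The next lemma is our power counting estimate. Put $w(h)=(1+H/(1+h))^{1/2}$. For an unlabelled skeleton, let $\Pi$ be the largest atom of the vector of total increments around a basis of cycles of its core.

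\begin{lemma}\label{le:scheme}
Fix a scheme with $\rho$ independent cycles, the numbers $h_a$ of links in its chains $a$, and a spanning tree $\cT$. Choose one end of each chain outside $\cT$. Let $j_v$ be the number of ends chosen at the node $v$, and $d_v$ its core degree. Suppose that $\cE$ depends only on the increments and reaches of $\lceil h_a/2\rceil$ specified links in each chain. Then
\[
\wt\le Cn^{\rho-1}L^\rho\;\PP_{\mathrm{free}}(\cE)\prod_{v\text{ white}}\eta_v\ \prod_a\frac{e^{-ch_a/H}}{H}\ \prod_{a\notin\cT}w(h_a),\qquad \eta_v=H\sigma^{2-d_v}\bar m^{j_v/2},
\]
where under $\PP_{\mathrm{free}}$ the links are independent and free. Moreover, summing over all rooted skeletons with $\rho$ independent cycles and no designated vertices,
\begin{equation}\label{eq:32}
\sum m_{\mathrm{root}}\,n^{-|A|}\,\Pi^{3/2}\le Cn^{\rho-1}L^{\rho/2}.
\end{equation}
\end{lemma}

Note that always $j_v\le d_v-1$, and that $2\le\bar m\le C\sigma$. Hence $\eta_v\le C$ if $d_v\ge3$. If only loops are chosen at $v$, then $j_v\le d_v/2$, and so
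\begin{equation}\label{eq:eta}
\eta_v\le\bar m^{-1/2}\ \text{ if } d_v=3,\qquad \eta_v\le C/\sigma\ \text{ if } d_v\ge4 .
\end{equation}
Note also that $H^{-1}\sum_he^{-ch/H}w(h)^{3/2}\le C$, so summing over the length of an unconstrained chain costs a constant.

\begin{proof}
In each chain, set aside two blocks of $\lfloor h_a/4\rfloor$ links that $\cE$ does not involve. We drop the requirement that black vertices be distinct, except within the first block of each chain. As $\sum p_i^2\ge1/(2H^2)$, the second moment method shows that $\lceil CH\rceil$ draws from $p$ contain a repetition with probability at least $c$. So the first block contributes $Ce^{-ch_a/H}$.

The core edges at a black node of size $m$ cut it into arcs of lengths $l_1,\dots,l_d$. Put $\Xi=\prod_k(m/l_k)^{1/2}$, and measure the labels at these edges relative to an end that was not chosen. By \eqref{eq:lc} their joint mass function is at most
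\[
C\,\Xi\prod_{k=1}^{d-1}m^{-1/2}e^{-c|x_k|/\sqrt m}.
\]
At the price of a factor $C\Xi$ we may thus treat them as independent variables with atoms at most $Cm^{-1/2}$. Condition on everything except these variables at the chosen ends and the increments of the second blocks of the chains outside $\cT$. Being closed is then one equation for each such chain, and the equations are independent. The one for a chain $a$ chosen at $v$ has probability at most $C(m_v+V_a)^{-1/2}$, where $V_a$ is the variance of the second block and $m_v=1$ for white $v$. By \eqref{eq:anti} we may replace $V_a$ by the size $s_a$ of that block.

The sum of $\Xi^{3/2}\ge\Xi$ over all $l_1,\dots,l_d$ is at most $Cm^{d-1}$. Put $d_v^+=d_v+1$ at the root and $d_v^+=d_v$ elsewhere. A black node thus contributes at most
\[
C\,\EE\Bigl[m^{d_v^+-2}\prod_{a\text{ chosen at }v}(m+s_a)^{-1/2}\Bigr],
\]
with $m$ the size of a free link. By exchangeability,
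\begin{equation}\label{eq:exch}
\EE\Bigl[\frac m{m+s_h}\Bigr]=\frac1{1+h}.
\end{equation}
Combine one factor $m$ with up to two chosen chains, and apply the Cauchy--Schwarz inequality with \eqref{eq:exch} and $\EE m=\sigma/H$. Combine each further chain with its own factor $m$, which gives at most $\sqrt m\le C\sigma/L$. Bound the remaining factors $m$ by $C\sigma$. Since $j_v\le d_v^+-1$ there are enough factors, and the contribution of the node is at most
\[
C\,\frac{\sigma^{d_v^+-2}}{H}\prod_{a\text{ chosen at }v}\frac{w(h_a)}{L}.
\]
A white node contributes at most $C\prod(1+h_a)^{-1/2}$, which is at most $\eta_v$ times the same expression. If there are $e$ chains, then there are $e+1-\rho$ nodes and $\sum_v(d_v^+-2)=2\rho-1$. Cyclic orders at nodes and twists of chains give a bounded factor. Multiplying, and using $\sigma H=n$, proves the first bound.

For \eqref{eq:32}, note that our bound on the closing probability also bounds $\Pi$. Orient the chains outside $\cT$ so that in- and outdegrees differ by at most one. This gives a choice of ends with $j_v\le d_v^+-2$. By H\"older's inequality and \eqref{eq:exch},
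\[
\EE[m(m+s_a)^{-3/4}]\le C\bar m\,(w(h_a)/L)^{3/2},
\]
and each further chain gives at most $m^{1/4}\le C\sigma L^{-3/2}$. For a white node, $\eta_v$ is replaced by $H\sigma^{2-d_v}\bar m^{3j_v/4}\le C$. Summing over the lengths finishes the proof.
\end{proof}

\subsection{Opening a mobile into a tree}\label{sec:open}

The following is a version for mobiles of the depth-first encoding of surplus edges in~\cite{ABG}. Explore a rooted mobile with $r$ independent cycles, keeping a stack of \emph{fans}, that is, of sequences of consecutive edges around a white vertex. Initially there is one fan, consisting of a marker in the root corner. At each step, look at what follows the end of the top fan around its vertex. There are three cases.
\begin{itemize}
\item It is an edge to a new black vertex, of degree $m$. Append it to the fan, and push the other $m-1$ edges of that vertex as new fans.
\item It is the beginning of the same fan. Remove the fan.
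\item It is the beginning of another fan (sign $+$) or, in the non-orientable case, possibly the end of another fan (sign $-$). Remove the top fan and concatenate it with that fan, which keeps its direction and its place in the stack.
\end{itemize}
The third case occurs exactly $r$ times. If we treat it like the second, the exploration describes a rooted plane tree mobile $\mT$, and the stack height is $W+1$.

Thus rooted mobiles correspond bijectively to trees $\mT$ with a \emph{marking}: blank indices $i_1<\dots<i_r$, stack positions $0\le y_j<W_{i_j}$, and signs. Let $i_j'$ be the first (sign $-$) or the last (sign $+$) index after $i_j$ at the vertex in position $y_j$. When the $2r$ marked vertices are distinct, the mobile is obtained by gluing $c_{i_j}$ to $c_{i_j'}$, and its faces arise by the reconnection rule of Section~\ref{sec:limit}. In all cases its labellings are the labellings of $\mT$ for which $\Delta=(\ell(c_{i_j})-\ell(c_{i_j'}))_{j\le r}$ vanishes.

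\section{Proofs in the orientable case}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{te:main}}

Let $x_1,x_2,x_3$ be independent uniform vertices of $\mM$ and let $d_i=d(x_i,\cdot)$. Label $\mM$ by $d_3$, root the resulting one-face mobile at a uniform corner, and open it into a marked labelled tree $\mT$. We write $\PP_{\mathrm{tree}}$ for the law of the uniform labelled tree.

\begin{lemma}\label{le:code}
We have $0<c_\Sigma(\theta)<\infty$, and the following hold.
\begin{enumerate}
\item The rescaled path $W$, marking and label process of $\mT$ converge in law to $\PP^\Sigma_\theta$. The number of rooted labelled one-face mobiles on $\Sigma$ is asymptotic to $c_\Sigma(\theta)(n\sigma/L)^r$ times the number of rooted labelled trees.
\item The density of the law of the unlabelled tree $\mT$ with respect to $\PP_{\mathrm{tree}}$ has a bounded moment of order $5/4$.
\item Let $\cE_\omega$ be sets of labelled trees, and let $\cE_\omega^+$ consist of the trees obtained from them by changing each label by at most $\omega L$. If $\limsup\PP_{\mathrm{tree}}(\cE_\omega^+)=O(\omega^\infty)$, then $\limsup\PP(\mT\in\cE_\omega)\to0$ as $\omega\to0$.
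\end{enumerate}
\end{lemma}

The first part gives the enumeration in Theorem~\ref{te:main}. It also shows that there are at least $c\,\cN n^{r+j-2}L^r$ maps with $j$ marked vertices. So by \eqref{eq:count}, for objects encoded injectively by mobiles with $j$ numbered faces,
\begin{equation}\label{eq:mean}
\text{expected number}\le C\,\frac{\wt}{n^{r+j-2}L^r}.
\end{equation}
In other words, the prefactor $n^{\rho-1}L^\rho$ in Lemma~\ref{le:scheme} becomes $L^{j-1}$.

For $0\le t\le d(x_1,x_2)$ define
\[
I_t=\{y:\ d_1(y)=t,\ d_2(y)=d(x_1,x_2)-t\},\qquad F(t)=\min_{I_t}d_3 .
\]
Each vertex of $I_t$ has a neighbour in each adjacent set $I_{t\pm1}$. As $\mM$ is bipartite, the increments of $F$ are $\pm1$. A \emph{run} is a maximal interval on which $F$ is monotone. Let $N_k$ be the number of runs of length at least $k$. The heart of the proof is the following polynomial improvement of the trivial bound.

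\begin{lemma}\label{le:runs}
There is a $\beta>0$ such that $\EE N_k\le C(L/k)^{1-\beta}$ for all $1\le k\le L$.
\end{lemma}

\begin{lemma}\label{le:unique}
We have $\max_t\diam I_t=o_p(L)$.
\end{lemma}

By \eqref{eq:dcirc} and Lemma~\ref{le:code}, the functions $d(c_{\lfloor Es\rfloor},c_{\lfloor Et\rfloor})/L$ are asymptotically equicontinuous. Pass to a subsequence and use Skorokhod's theorem. We may then assume that the convergence in Lemma~\ref{le:code} is almost sure, that these functions converge uniformly to a continuous pseudo-metric $D$, and that the set of pairs $(i/E,j/E)$ with $c_i,c_j$ at the same vertex of $\mT$ converges in the Hausdorff sense to a set $\cR$.

\begin{lemma}\label{le:holder}
Almost surely, for every $0<\delta<1$ there is a finite random $C_\delta$ with $D\le D^*\le C_\delta D^{1-\delta}$.
\end{lemma}

For a vertex $u$ let $t_u\in[0,1]$ be the time of a blank corner of $u$, or of a corner with minimal label if $u=x_3$. Put $d^*(u,v)=L\,D^*(t_u,t_v)$. Lemma~\ref{le:holder} gives, uniformly in $u$ and $v$,
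\begin{equation}\label{eq:dstar}
d^*(u,v)/L\le C_\delta\,(d(u,v)/L)^{1-\delta}+o(1).
\end{equation}

\begin{lemma}\label{le:desc}
Uniformly over all $u,v$ joined by a path along which $d_3$ decreases, $d^*(u,v)\le d(u,v)+o_p(L)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{te:main}]
Fix $\epsilon>0$, let $k=\lceil\epsilon L\rceil$, and let $\gamma$ be a geodesic from $x_1$ to $x_2$. Consider a run $[t,t']$ of length at least $k$, say an increasing one. Along any geodesic towards $x_2$ from a minimiser of $d_3$ in $I_t$, the function $d_3$ increases for $t'-t$ steps. By Lemmas~\ref{le:unique} and~\ref{le:desc} and by \eqref{eq:dstar},
\[
d^*(\gamma(t),\gamma(t'))\le t'-t+o_p(L).
\]
The shorter runs have total length at most $\sum_{j<k}N_j$. So the rest of $\gamma$ can be cut into at most $Q=1+N_k+k^{-1}\sum_{j<k}N_j$ pieces of length at most $k$. Lemma~\ref{le:runs} gives $\EE Q\le C\epsilon^{\beta-1}$. Applying \eqref{eq:dstar} to these pieces,
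\[
\frac{d^*(x_1,x_2)}L\le\frac{d(x_1,x_2)}L+Q\bigl(C_{\beta/2}\,\epsilon^{1-\beta/2}+o_p(1)\bigr).
\]
By Lemma~\ref{le:code}(2) the blank indices are asymptotically equidistributed, so $t_{x_1}$ and $t_{x_2}$ are asymptotically independent uniform times. Taking the limit and letting $\epsilon\to0$, we get $D^*\le D$ almost everywhere on $[0,1]^2$. By continuity $D=D^*$. The correspondence $c_{\lfloor Et\rfloor}\leftrightarrow t$ and the equidistribution now give convergence to $\cS^\Sigma_\theta$. This limit does not depend on the subsequence.
\end{proof}

\subsection{Proving Lemma~\ref{le:code}}

For $r=0$ this is Theorem~\ref{te:mar}, so let $r\ge1$. Let $\hat\nu$ be $\PP_{\mathrm{tree}}$ times the measure giving mass $(n\sigma)^{-r}$ to each marking that produces a one-face mobile on $\Sigma$. Our law is $\hat\nu$ conditioned on $\Delta=0$.

We use Theorem~\ref{te:mar}, the equidistribution of blanks, the moment bounds on $\max W/\sigma$, and the continuity of passage times at almost every level. Together they show that $\hat\nu$, after rescaling, converges weakly to $\nu$. Markings with a repeated vertex have vanishing mass, since a repetition fixes the value of some $y_j$. The measure $\nu$ is not zero. Indeed, taking the $t_j$ close together and the $y_j$ small realises any order of the $t_j'$. The order $t_1'<\dots<t_r'$ with all signs $+$ is admissible for even $r$, and the reverse order with all signs $-$ always gives one circle.

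Given the unlabelled marked tree, $\Pi$ is the largest atom of $\Delta$. There are $E!/(n+1)!$ unlabelled rooted trees, so Lemma~\ref{le:forest} and \eqref{eq:32} give
\begin{equation}\label{eq:UI}
\int(L^r\Pi)^{3/2}\,d\hat\nu\le C .
\end{equation}
Given the unlabelled tree, all label differences are centred and log-concave. So by \eqref{eq:lc} and Theorem~\ref{te:mar} their largest conditional variance is $O_p(L^2)$. By \eqref{eq:UI} we may therefore restrict attention to marked trees for which these variances are at most $KL^2$ and $L^r\Pi\le K$, with $K$ large. Fix a sequence of such trees, and let $\lambda$ be the vector of labels of the marked vertices.

\smallskip\noindent\emph{A local limit theorem.}
The subtree spanned by the root and the marked vertices consists of boundedly many chains and branch points. Replace each black branch point by the cycle formed by its arcs. We obtain a graph of bounded size. The increments along its edges are independent centred log-concave variables, conditioned to sum to zero around each of these cycles. Pass to a subsequence along which the graph is fixed and each variance divided by $L^2$ converges.

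If this limit is positive, the increment is asymptotically normal. For an arc this is the central limit theorem. For a chain it follows from Lindeberg's theorem, because the summands $b_j$ have bounded kurtosis and those with large variance are nearly normal. Log-concavity turns this into a local limit theorem, with domination by \eqref{eq:lc}. The increments along the other edges are $o_p(L)$; we condition on them and contract these edges.

Hence $\lambda/L$ converges in law to a Gaussian vector $\lambda_\infty$. The corresponding $\Delta_\infty$ has a density $\varphi$, because $L^r\Pi\le K$. So the $r$ marked pairs form a forest on the contracted graph, and prescribing $\Delta$ eliminates $r$ labels. The sum over the remaining labels is a Riemann sum of Gaussian kernels. For bounded continuous $\phi$ and $x/L\to x_\infty$ we obtain
\begin{equation}\label{eq:LLT}
L^r\,\EE[\phi(\lambda/L);\Delta=x]\to\varphi(x_\infty)\,\EE[\phi(\lambda_\infty)\mid\Delta_\infty=x_\infty].
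\end{equation}

\smallskip\noindent\emph{A coupling.}
Given $\lambda$, the labelling is uniform subject to its values at the root and the marked vertices, and to $\ell(v')\ge\ell(v)-1$ along the directed edges of the looptree. The labellings given two possible values $\lambda,\lambda'$ can be coupled so that they differ everywhere by at most $|\lambda-\lambda'|_\infty$.

To see this, run the two single-site heat-bath chains with the quantile coupling, starting from the minimal labellings. The bound holds initially. It is preserved, since the values allowed at a vertex form an interval whose ends are $1$-Lipschitz in the other labels. The chains are irreducible: among the vertices where a non-minimal labelling exceeds the minimal one by most, some vertex can be lowered, since otherwise a directed cycle would have all increments equal to $-1$.

\smallskip\noindent\emph{Conclusion.}
Let $f$ be a bounded Lipschitz function of the rescaled path, marking and label process. By the coupling, its conditional mean is uniformly Lipschitz in $\lambda/L$. By \eqref{eq:LLT} and the Arzel\`a--Ascoli theorem, the difference
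\[
L^r\,\EE[f;\Delta=0]-(2\epsilon)^{-r}\,\EE[f;|\Delta|_\infty\le\epsilon L]
\]
tends to zero as $\sigma\to\infty$ and then $\epsilon\to0$, uniformly over the trees under consideration. Both terms are $O(L^r\Pi)$, so by \eqref{eq:UI} the same holds after integration against $\hat\nu$.

We also get $\nu(|\Delta|_\infty<\epsilon)\le C\epsilon^r$. By Fatou's lemma $\Gamma$ is invertible almost everywhere and $c_\Sigma(\theta)<\infty$. Dominated convergence now gives
\[
L^r\int f\,\one_{\Delta=0}\,d\hat\nu\to c_\Sigma(\theta)\int f\,d\PP^\Sigma_\theta ,
\]
which is (1). Part (2) follows from \eqref{eq:UI} and H\"older's inequality, because the markings of a tree have total mass at most $C(\max W/\sigma)^r$.

For (3), we use \eqref{eq:LLT} again. Outside an event of arbitrarily small probability, the value $\lambda_0$ of $\lambda$ under the conditioned law satisfies $\PP(|\lambda-\lambda_0|_\infty\le\omega L)\ge c\,\omega^{2r}-o(1)$, with $c$ independent of $\omega$. The coupling then gives $\PP(\cE_\omega\mid\lambda=\lambda_0)\le C\omega^{-2r}\PP(\cE_\omega^+)$ for large $\sigma$, both probabilities being conditional on the unlabelled tree. The right side tends to zero in probability under $\PP_{\mathrm{tree}}$, and by (2) also under our law. \qed

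\subsection{Proving Lemma~\ref{le:runs}}

We begin with an estimate for two independent sequences of free links, with walks $S'$ and $S''$. Put $\Lambda=L/k$. Let $q(h)$ be the probability that for all $1\le i,j\le h$,
\begin{align}
S_i'<0\ &\Longrightarrow\ \uS_i'\le-k,\label{eq:C2}\\
S_i'+S_j''&\ge\min(\uS_i',\uS_j'')-1.\label{eq:C3}
\end{align}

\begin{lemma}\label{le:walks}
There is an absolute constant $\beta>0$ such that $q(h)\le C\Lambda^{1-\beta}(1+\min(h,H))^{-1/2}$.
\end{lemma}

The idea is a dichotomy. If links of size above $k^2$ carry most of the variance, then \eqref{eq:C2} alone suffices. Otherwise the walks look diffusive at most scales, and each such scale is a new chance to violate \eqref{eq:C3}.

\begin{proof}
We may assume $1\le h\le H$. Let $v(x)=\EE\min(m,x^2)$ and $\Phi(x)=v(x)/x^2\le1$. Then $v$ increases to $\bar m$ and $\Phi$ decreases. Put $Q_i=\max_{j\le i}(|S_{j-1}|+R_j)$. By \eqref{eq:link} we have $\PP(R\ge x)\le C\Phi(x)$. Doob's inequality for the martingale $\sum_j\xi_j\one_{R_j<x/2}$ then gives, for every stopping time $T$,
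\begin{equation}\label{eq:doob}
\PP(Q_T\ge x)\le C\,\Phi(x)\,\EE T .
\end{equation}

Let $h_0=\lceil1/\Phi(k)\rceil$. Let $\tau$ be the first $i$ with $S_i'<0$, and let $T$ be the minimum of $h_0$ and the first $i$ with $R_i'\ge k$. Condition \eqref{eq:C2} forces $\tau\ge\min(T,h)$. By \eqref{eq:SA},
\[
\PP(\tau\ge T)\le\PP(\tau\ge h_0)+\PP(R\ge k)\sum_{i\le h_0}\PP(\tau\ge i)\le Ch_0^{-1/2}.
\]
So $q(h)\le Ch^{-1/2}+Ch_0^{-1/2}$. Moreover $h_0^{-1/2}\le\sqrt{\bar m}/k\le\Lambda h^{-1/2}$. This proves the lemma if $\Lambda$ is bounded or if $h\le\Lambda^{2-2\beta}h_0$. In the remaining case $hv(k)\ge\Lambda^{-2\beta}L^2$, while $h\bar m\le L^2$. Hence
\begin{equation}\label{eq:flat}
\bar m\le\Lambda^{2\beta}v(k),
\end{equation}
and it suffices to show that $q(h)\le C\Lambda^{-\beta}h_0^{-1/2}$.

Put $x_0=k\Lambda^{1/4}$. As $\EE\min(\tau,h_0)\le C\sqrt{h_0}$, Inequalities \eqref{eq:doob} and \eqref{eq:flat} give
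\begin{equation}\label{eq:over}
\PP(\tau\ge T,\ Q_T'\ge x_0)\le C\Lambda^{2\beta-1/2}h_0^{-1/2}.
\end{equation}
On the event $\{\tau\ge T,\,Q_T'<x_0\}$ we advance both walks in rounds, starting $S'$ at time $T$ and $S''$ at time $0$, with scale $x_0$. A round with scale $x$ adds $\lceil K/\Phi(x)\rceil$ links to each walk. The next scale $x^+$ is the maximum of $2x$ and the new values of $Q'$ and $Q''$. Let $\mathcal F$ be the event that \eqref{eq:C3} holds for all pairs of new indices. We claim that for a suitable constant $K$, given the past,
\begin{equation}\label{eq:round}
\EE\Bigl[\frac{x^+}{x}\,\frac{v(x)}{v(x^+)}\Bigr]\le C\qquad\text{and}\qquad \EE\Bigl[\one_{\mathcal F}\,\frac{v(x)}{v(x^+)}\Bigr]\le1-c .
\end{equation}
By \eqref{eq:doob}, $\PP(x^+\ge2^ix)\le C4^{-i}v(2^ix)/v(x)$ for $i\ge2$. Summing over $i$ gives the first bound.

The second is clear if $v(2x)>2v(x)$. Otherwise $3x^2\PP(m>4x^2)\le v(2x)-v(x)\le v(x)$, so that
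\[
\PP(m>4x^2)\le\Phi(x)/3\qquad\text{and}\qquad\EE[m;\,m\le4x^2]\ge2v(x)/3 .
\]
Call a link small if $m\le4x^2$ and $R\le K_1x$. For a large constant $K_1$, \eqref{eq:link} shows that a link is small with probability at least $1-\Phi(x)/2$, and that $\EE[\xi^2;\text{small}]\ge cv(x)$. So with probability at least $c(K)>0$ all new links are small. Given this, the new steps are independent, symmetric and bounded by $K_1x$, with total variance at least $cKx^2$ in each walk. For large $K$, the Berry--Esseen theorem shows that each walk reaches $(-\infty,-3K_1x]$ with probability at least $1/4$. At the first such indices,
\[
S_i'+S_j''\le-6K_1x\qquad\text{and}\qquad\min(\uS_i',\uS_j'')\ge-4K_1x .
\]
This violates \eqref{eq:C3} and proves \eqref{eq:round}.

By H\"older's inequality and \eqref{eq:round}, there is an absolute $\gamma\in(0,1)$ such that $x^\gamma/v(x)$, set to zero once \eqref{eq:C3} has been violated, is a supermartingale along the rounds. Stop when $x\ge k\Lambda^{1/2}$. This takes $O(\log\Lambda)$ rounds of $O(\Lambda h_0)$ links, so fewer than $h$ links are used. By \eqref{eq:flat}, the probability of no violation is at most $\Lambda^{2\beta-\gamma/4}$. Together with \eqref{eq:over}, this proves the lemma with $\beta=\gamma/12$.
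\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:runs}]
By symmetry it suffices to count increasing runs. All but at most two of them start at an interior local minimum $t$ with $F(t)>0$. Let $z\in I_t$ satisfy $d_3(z)=F(t)$, and put
\[
\ell_i=d_i-d_i(z),\qquad \ell=\min(\ell_1,\ell_2,\ell_3).
\]
This is a suitable labelling, and $\ell_1+\ell_2\ge0$ everywhere. No neighbour of $z$ has two of the $\ell_i$ equal to $-1$, because a neighbour closer to $x_1$ or $x_2$ lies in $I_{t\pm1}$ and so has $\ell_3=1$. A canonical path that leaves $z$ towards $x_i$ must therefore end at $x_i$. So the mobile has three faces, all incident to $z$. The mobile, the numbering of its faces and the vertex $z$ determine $(\mM,x_1,x_2,x_3,t)$, so \eqref{eq:mean} applies.

The vertex $z$ is a white node. If its core degree is at least four, then Lemma~\ref{le:scheme} and \eqref{eq:eta} bound the expected number by $CL^2/\sigma=O(1)$. Otherwise three distinct chains start at $z$, separating the pairs of faces $12$, $23$ and $13$. Call their walks $S$, $S'$ and $S''$. On the first chain $\ell=\ell_1=\ell_2$, so $S\ge0$.

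We check that \eqref{eq:C2} holds if the run has length at least $k$. Let $b$ be the $i$th white vertex of the second chain, with $\ell(b)<0$. In face $2$, the canonical paths from $z$ and $b$ meet at a vertex $y$ with label $-j\ge\uS_i'-1$. Then $y\in I_{t+j}$, and
\[
\ell_3(y)\le\ell_3(b)+d(b,y)=2\ell(b)+j<j .
\]
So $F(t+j)<F(t)+j$, which forces $j>k$ and hence $\uS_i'\le-k$.

Condition \eqref{eq:C3} expresses that there is no shortcut through face $3$, a constraint in the spirit of~\cite{Mi13}. Let $b$ be the $i$th white vertex of the second chain and $a$ the $j$th one of the third. From $d(x_1,x_2)\le d_1(a)+d(a,b)+d_2(b)$ we get $\ell(a)+\ell(b)+d(a,b)\ge0$. Bounding $d(a,b)$ by \eqref{eq:dcirc}, for the contour interval of face $3$ that passes through $z$, gives \eqref{eq:C3}.

Impose these conditions on the first halves of the chains. Let $h_{12},h_{23},h_{13}$ be their lengths and $h_{(1)}\le h_{(2)}\le h_{(3)}$ the same numbers in order. By \eqref{eq:SA} and Lemma~\ref{le:walks},
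\[
\PP_{\mathrm{free}}(\cE)\le C\Lambda^{1-\beta}(1+h_{12})^{-1/2}\bigl(1+\min(h_{23},h_{13},H)\bigr)^{-1/2}.
\]
Whichever chain is the shortest, the sum of this bound over $h_{(1)}\le h_{(2)}$ is at most $C\Lambda^{1-\beta}(1+h_{(2)}/H)^{1/2}$. Apply Lemma~\ref{le:scheme} with the shortest chain in $\cT$ and no end chosen at $z$, so that $\eta_z=H/\sigma$. The sums over all other lengths cost a constant. The expected number is thus at most
\[
CL^2\cdot\frac H\sigma\cdot\frac{\Lambda^{1-\beta}}H\le C\Lambda^{1-\beta}.\qedhere
\]
\end{proof}

\subsection{Proving Lemma~\ref{le:unique}}

As in~\cite{Mi09}, we use two sources. Fix $\delta>0$ and let $k=\lceil\delta L\rceil$. The function $\diam I_t$ is $2$-Lipschitz and vanishes at both ends. So it suffices to show that the expected number of $t$ with $\diam I_t>2k$ is $o(L)$.

For such a $t$ take $\ell=\min(d_1-t,\ d_2-d(x_1,x_2)+t)$. The mobile has two faces. Vertices incident to both have non-negative labels. Each $z\in I_t$ has label $0$ and is incident to both faces, by the argument of the previous proof. Choose $z,z'\in I_t$ with $d(z,z')>2k$. In Lemma~\ref{le:scheme}, the sum over the length of a chain whose walk is non-negative costs, by \eqref{eq:SA}, at most
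\[
\frac CH\sum_h(1+h)^{-1/2}w(h)e^{-ch/H}\le\zeta:=CH^{-1/2}\log L .
\]
For each choice of root there are three cases.

First, $z$ or $z'$ may have core degree at least three. One of its chains separates the two faces, so by \eqref{eq:eta} the expected number is at most $CL\,\bar m^{-1/2}\zeta\le C\log L$.

Second, both have core degree two and, once they are designated, no chain joins them. Identify $z$ with $z'$, which encodes the equality of their labels. This gives a scheme with $r+2$ independent cycles and a white node carrying four non-negative chains, none of them a loop. The proof of Lemma~\ref{le:scheme} does not use the embedding, so the expected number is at most $CnL^2\cdot H\sigma^{-2}\cdot\zeta^4\le C\log^4L$.

Third, both have core degree two and a chain joins them. By \eqref{eq:dcirc} it has a link of reach at least $k$. Removing this chain and identifying its ends leaves a closed skeleton with a designated vertex of degree two, both of whose chains are non-negative. The weight factorises, and the expected number is at most $CL\cdot H\zeta^2\cdot\alpha\le C\alpha L\log^2L$, where
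\[
\alpha=\sum_{h\le N}\PP\bigl(S_1,\dots,S_h\ge0,\ S_h=0,\ \max\nolimits_{i\le h}R_i\ge k\bigr).
\]
Cut such a walk at its zeros. The total probability of one non-negative excursion is at most $\PP(\xi\ge0)\le1-c$. So, at the cost of a constant, we may assume that there is a single excursion. At most one cyclic shift of a bridge is strictly positive in its interior. By \eqref{eq:link} and \eqref{eq:anti},
\[
\alpha\le C\sum_{h\le N}\frac1h\,\EE\min\bigl(s_h^{-1/2},\ s_h/k^2\bigr)\le Ck^{-2/3}\log L .
\]
All three contributions are $o(L)$. \qed

\subsection{Proving Lemma~\ref{le:holder}}\label{sec:holder}

We prove the two inequalities in turn.

\begin{proof}[The bound $D\le D^*$]
By \eqref{eq:dcirc} and the gluing of marked corners, we only need to show that $D(s,t)=0$ if $s\approx t$. Clearly $D$ vanishes on $\cR$. By \eqref{eq:same}, every pair in $\cR$ satisfies $s\approx t$.

For rational $q\in(0,1)$ and $x\le X_q$ let
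\[
T_q^-(x)=\inf\{t>q:X_{t-}\le x\},\qquad T_q^+(x)=\min\bigl(1,\inf\{t>q:X_t<x\}\bigr).
\]
Under $\PP_{\mathrm{tree}}$, given the path up to time $\lfloor qE\rfloor$, the $W_{\lfloor qE\rfloor}+1$ pending subtrees are exchangeable. So those in a window of $\epsilon\sigma$ stack positions determined by the past have total size $O_p(\epsilon E)$. It follows that almost surely
\begin{equation}\label{eq:pass}
T_q^-(x)=T_q^+(x)
\end{equation}
whenever $x=X_{s-}$ for a jump time $s<q$, or $x=\inf_{[q',q]}X$ for a rational $q'<q$. By absolute continuity this also holds under $\PP^\Sigma_\theta$.

Let $s\approx t$ with $s<t$, and put $x=X_{t-}$. Suppose that $X_{s-}=x<X_s$. By \eqref{eq:pass}, for $q$ just after $s$, the time at which $W$ returns to the level it had before the corresponding jump converges to $t$. So $(s,t)\in\cR$.

Suppose instead that $X_s=x$. There cannot be two times $u<u'$ in $(s,t)$ with left limit $x$, as one sees from \eqref{eq:pass} with $s<q'<u<q<u'$. Splitting the interval if needed, we may assume that there is none. Take continuity points $s<s'<s''<t$. Pair a minimiser of $W$ on $[s'E,s''E]$ with the first index after $s''E$ at the same level. These are corners of one vertex, and the limit points of the pair tend to $(s,t)$ as $s'\downarrow s$. So again $(s,t)\in\cR$.
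\end{proof}

For the other bound we record two facts. First, by compactness and the definition of $D^*$, the following holds uniformly: the $D^*$-distance between the times of two corners of the same vertex of $\mM$ is $o(1)$, and that between the ends of a canonical path of length $l$ is at most $l/L+o(1)$.

Second, $Z$ is H\"older continuous with every exponent less than $1/4$ also under $\PP^\Sigma_\theta$. Indeed, the unconditioned Gaussian process is the sum of the conditioned one and an independent symmetric term, and H\"older functions form a vector space. Since $D\le D^*$, every $D$-ball of small radius $\epsilon$ therefore has measure at least $\epsilon^5$.

\begin{lemma}\label{le:good}
Let $\Sigma$ be orientable. Call a vertex $y$ \emph{$(k,J)$-good} if any two vertices within distance $k$ of $y$ are joined by a concatenation of at most $J$ canonical paths for $d_3$, each of length at most $Kk$ and used in either direction. For a suitable constant $K$ and all $k\le L$, a uniform vertex fails to be $(k,J)$-good with probability at most $C(L/k)^2e^{-cJ}$.
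\end{lemma}

\begin{proof}
Let $a=d_3(y)$. If $a\le2k$, two paths to $x_3$ suffice. Otherwise, for each integer $t\in(k,2k]$ take $\ell=\min(d_3,\ d(y,\cdot)+a-2t)$, whose sources are $x_3$ and $y$. Vertices incident to both faces have label at least $a-t\ge a-2k$. Call them \emph{low} if their label is at most $a+k$. Within distance $k$ of $y$ we have $\ell<d_3$. So a canonical path for $d_3$ starting there reaches face $3$ at a low vertex, after at most $3k$ steps.

In face $3$, canonical paths for $\ell$ are canonical for $d_3$. Indeed, at a vertex of this face every $d_3$-descending edge is $\ell$-descending, and the edge selected by the local rule for $\ell$ stays in the face and is thus $d_3$-descending. This is where we use the orientation.

Call a link large if its reach exceeds $(K-4)k$. Large links cut the chains separating the two faces into \emph{pieces}. Canonical paths in face $3$ lead from all low vertices of one piece to a common vertex, in at most $Kk$ steps. Suppose that $j$ pieces contain low vertices. Then each vertex of the ball is joined by two canonical paths to one of $j$ vertices. The ball is connected and every edge is canonical, so $y$ is $(k,5j)$-good.

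If $y$ is not $(k,J)$-good, then for each of the $k$ values of $t$ some half of a chain has the following property: at least $cJ$ of its pieces contain a label within $3k$ of its minimum. This event is increasing in the reaches. We bound its probability for $h$ free links, given their sizes.

Fix a level $u\in k\mathbb Z$ with $u\le0$. From a stopping time $i$ with $S_i\le u+4k$, go to the first $i'$ at which the added size is at least $K_2k^2$. By symmetry and \eqref{eq:anti}, $\PP(S_{i'}<u)\ge1/3$ if $K_2$ is large. By \eqref{eq:link}, if $K$ is then taken large, the probability of a large link strictly before $i'$ is at most $1/12$. The same bound applies to all remaining links if there is no such $i'$. So the walk enters a new piece while staying in $[u,\infty)$ with probability at most $3/4$. Iterating, and summing over $u$, the probability of our event is at most
\[
Ce^{-cJ}\sum_u\PP\bigl(\min S\le u+4k\bigr)\le Ce^{-cJ}\bigl(1+\sqrt{h\bar m}/k\bigr).
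\]
By Lemma~\ref{le:scheme} and \eqref{eq:mean}, the expected number of such $t$ is at most $CL\cdot(L/k)e^{-cJ}$. Dividing by $k$ gives the claim.
\end{proof}

\begin{proof}[The bound $D^*\le C_\delta D^{1-\delta}$ for orientable $\Sigma$]
Take $k=\lceil2^{-i}L\rceil$ and $J=i^2$. By Fatou's lemma and the Borel--Cantelli lemma, almost surely for all large $i$, the lower limit of the proportion of vertices that are not good is at most $e^{-ci^2}$. This is less than the measure of any ball of radius $2^{-i-2}$. So if $D(s,t)<2^{-i-1}$, then along a subsequence both $c_{\lfloor Es\rfloor}$ and $c_{\lfloor Et\rfloor}$ lie within distance $k$ of a good vertex. Hence $D^*(s,t)\le Ki^22^{-i}$. As $D^*$ is bounded, this proves the claim.
\end{proof}

\subsection{Proving Lemma~\ref{le:desc}}

Call a sequence of labels \emph{$\omega$-decreasing} if no term exceeds an earlier one by more than $\omega L$. Its \emph{drop} is its first term minus its last. We first show that for each $\delta>0$,
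\begin{equation}\label{eq:mono}
\lim_{\omega\to0}\limsup\PP\bigl(\text{the loop graph has an $\omega$-decreasing path with drop at least }\delta L\bigr)=0 .
\end{equation}
We may erase loops and cut the path at the $r$ glued vertices. So it suffices to consider simple paths in the looptree of $\mT$. Take $K$ equally spaced corners, including $c_0$. For large $K$ we may assume that labels oscillate by at most $\delta L/20$ between consecutive ones, and that all label differences have variance at most $KL^2$ under $\PP_{\mathrm{tree}}$ given the unlabelled tree. By Lemma~\ref{le:code}(3), after adjusting constants, it suffices to show that the probability under $\PP_{\mathrm{tree}}$ is then $O(\omega^\infty)$.

Consider any walk with independent centred log-concave steps and total variance $O(L^2)$. Cut it greedily into $O(\omega^{-3/2})$ blocks of variance at least $\omega^{3/2}L^2$, with a possible remainder. The sum of a block exceeds $\omega L$ with probability at least $c$. So outside an event of probability $O(\omega^\infty)$, any $\omega^{-1/8}$ consecutive blocks contain such a block, and each block without its last step has range at most $\omega^{2/3}L$. In that case, every $\omega$-decreasing stretch with steps bounded by $\epsilon L$ has drop at most
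\begin{equation}\label{eq:drop}
C\omega^{-1/8}(\omega^{2/3}+\epsilon)L .
\end{equation}

Apply this, in both directions, to the halves of the $O(\omega^{-3})$ bridges with $m_i>\omega^{3/2}\sigma$, whose steps are $o_p(L)$. The probability that some other bridge has range above $\omega^{1/2}L$ is at most $C_p\sum(m_i/\omega\sigma)^p\le C_p\,\omega^{p/2-3}$ for all $p\ge2$. So we may assume that every $\omega$-decreasing arc of a cycle of the looptree has drop at most $\omega^{1/2}L$.

Our path then passes from one cycle to another at vertices $u,u'$ where it has dropped by about $\delta L/4$ and $3\delta L/4$. The part of the looptree that $u$ cuts off from $u'$ is a contour interval with oscillation more than $\delta L/20$. So it contains one of the $K$ corners, and the same holds for $u'$. Thus $u$ and $u'$ lie on the tree path between two of these corners. The labels of the white vertices on that path form a walk of the above kind. Now \eqref{eq:drop}, with $\epsilon=\omega^{1/2}$, excludes a drop of $\delta L/3$. This proves \eqref{eq:mono}.

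Let $P$ be a descending path from $u$ to $v$. By \eqref{eq:dstar} we may assume that it is longer than $\delta L$. Each of its edges jumps over a contour interval as in Lemma~\ref{le:bij}. Replacing edges by these intervals gives a path in the loop graph. By \eqref{eq:mono}, with high probability and for all $P$ at once, one of the first $\lceil\delta L\rceil$ intervals has oscillation more than $\omega L$. By Lemma~\ref{le:code} it has macroscopic length.

Sample a large fixed number of independent uniform vertices. With high probability every such interval contains a corner of one of them, say of $y$. The canonical path from this corner passes through the lower end $u'$ of the edge in question. So $P$, from $u'$ on, is part of a geodesic from $y$ to $x_3$. By Lemma~\ref{le:unique} for the pair $(y,x_3)$, the vertex $v$ is within $o_p(L)$ of the vertex $v'$ with the same label on the canonical path. By \eqref{eq:dstar} and the first fact recorded in Section~\ref{sec:holder},
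\[
d^*(u,v)\le d^*(u,u')+d^*(u',v')+d^*(v',v)\le C_{1/2}\,\delta^{1/2}L+d(u,v)+o_p(L).
\]
As $\delta$ was arbitrary, the lemma follows. \qed

\subsection{Proving Corollaries~\ref{co:all} and~\ref{co:stable}}

\begin{proof}[Proof of Corollary~\ref{co:all}]
Every $\theta\in\Theta$ arises in \eqref{eq:hyp}: choose the large faces and add a suitable number of quadrangles. A diagonal argument with Theorem~\ref{te:main} gives the continuity. By compactness of $\Theta$, both statements of the theorem then hold uniformly over all lists as $\sigma\to\infty$, with $\theta_i=(m_i-1)/\sigma$. It remains to condition on the list.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:stable}]
For pointed planar maps, Lemma~\ref{le:bij} shows that the list consists of the non-zero values among $E+1$ independent samples from $\pi$ conditioned to have sum $E$. The associated centred walk, divided by $b_E$, converges to the stable bridge. By Kallenberg's criterion~\cite{Ka}, convergence of processes with exchangeable increments entails that of their quadratic variations and ranked jumps. Thus $(\sigma/b_E,(m_i/\sigma)_i)$ converges to $(\varsigma,\theta)$. Also $n/E\to\pi_0$.

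By the uniform enumeration above, passing to genus $g$ biases the list by $n^{2g-1}\sigma^gc_\Sigma(\theta)$, up to a bounded factor that tends to one as $\sigma\to\infty$. So we only need uniform integrability of $(\sigma/b_E)^g$. Given the list, the value of the walk at half time has bounded mean, variance of order $\sigma^2$ and fourth moment $O(\sigma^4)$. For large $\sigma$ it is therefore below $-c\sigma$ with probability at least $c$. By the local limit theorem the first half has bounded density with respect to the free walk $\tilde W$. As the steps are at least $-1$, the quantity $\EE\exp(-\tilde W_{\lfloor E/2\rfloor}/b_E)$ is bounded. Hence $\PP(\sigma\ge xb_E)\le Ce^{-cx}$, and Corollary~\ref{co:all} applies, jointly with $\sigma/b_E$.
\end{proof}

\section{Proofs in the non-orientable case}\label{sec:non}

Now all $m_i=2$, so $\theta=0$ and $L=(8N)^{1/4}$. An orientation was used only in Lemma~\ref{le:bij} and in the upper bound of Lemma~\ref{le:holder}. Once these are established, Section~\ref{sec:proofs} proves Theorem~\ref{te:non}.

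\begin{proof}[Proof of Lemma~\ref{le:bij} for quadrangulations]
This is the construction of Chapuy and Do{\l}\k{e}ga~\cite{CD}, in terms of Bettinelli's level loops~\cite{Be}. We direct the loops at random, which removes any dependence on a root. Erasing the black vertices, we view a mobile as a map $T$ whose labels change by at most one along edges.

An \emph{arc at level $h$} of $T$ is a maximal contour interval with labels greater than $h$ that is not a whole face. Each side of an edge labelled $(h,h+1)$ bounds exactly one such arc. So the arcs at level $h$ join up into closed loops. Direct every loop. Join each corner labelled $h+1$, along its arc at level $h$, to the corner at which that arc terminates. If it has the least label of its face, join it instead to a new vertex in the face.

The new edges do not cross. They cut the faces into one region for each side of an edge of $T$. This region is a triangle if the edge has equal labels, a digon if an arc terminates there, and a quadrangle labelled $(h,h+1,h,h-1)$ if an arc starts there. Erasing $T$ thus leaves a suitably labelled quadrangulation with the properties in the lemma.

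Conversely, take a suitably labelled quadrangulation. At a vertex that is not a local minimum, consider a gap between consecutive descending edges. Either it is a top corner of a face, or its first and last corners are middle corners of faces of type $(h,h+1,h,h-1)$. This pairing of middle corners joins such faces into closed loops, which we direct. In each such face, join the top corner to the middle corner by which the loop enters. In every other face, join the two top corners. Each gap receives one edge, so each corner of the resulting graph $T$ contains one descending edge.

By descending, we find a local minimum in each component of $\Sigma\setminus T$. Each component has Euler characteristic at most one, and counting vertices and edges shows that these sum to the number of local minima. So each component is a disc containing one local minimum. An edge from label $h+1$ to a corner labelled $h$ cuts off from this minimum only corners with labels greater than $h$, because they must descend through one of its ends. So it runs along its arc. Two consecutive corners labelled $h+1$ in an arc use the same direction, since otherwise edges would cross or a region would have two pairs of equal labels. Each edge $(h,h+1)$ of $T$ has a digon on exactly one side, so the directions agree along loops.

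The two constructions are therefore mutually inverse. Matching an arc with the face containing its initial edge identifies the two kinds of loops. Giving each directed object the weight $2^{-\#\text{loops}}$ yields the coupling.
\end{proof}

\begin{proof}[The bound $D^*\le C_\delta D^{1-\delta}$ for quadrangulations]
We use a volume argument, as in~\cite{LG13,Mi13}. Let $V_\epsilon(Z)$ be the Lebesgue measure of $\{t:Z_t\le\min Z+\epsilon\}$. Without conditioning, $Z$ is a multiple of the head of the Brownian snake. Le Gall~\cite[Cor.~6.2]{LG10} proved that $\sup_{\epsilon>0}V_\epsilon(Z)/\epsilon^{4-\delta}$ then has finite moments of all orders, for each $\delta\in(0,1)$.

Given $X$ and the marking, write $Z=Z^0+\EE[Z\mid\Delta]$. The two terms are independent and $Z^0$ has the conditioned law. The second term is bounded by $|G|\sqrt{\max X}$, where $G=\Gamma^{-1/2}\Delta$ is a standard Gaussian vector. If $\max X\le\epsilon^{-2}$ and $|G|\le\epsilon^2$, then $V_\epsilon(Z^0)\le V_{3\epsilon}(Z)$. Hence, given $X$ and the marking,
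\[
\PP\bigl(V_\epsilon(Z^0)\ge\epsilon^{4-\delta}\bigr)\le C\epsilon^{-2r}\,\PP\bigl(V_{3\epsilon}(Z)\ge\epsilon^{4-\delta}\mid X\bigr)+\one_{\max X>\epsilon^{-2}} .
\]
By Lemma~\ref{le:code}(2) and H\"older's inequality, $\PP^\Sigma_0(V_\epsilon(Z)\ge\epsilon^{4-\delta})=O(\epsilon^\infty)$.

The vertices $x_1$ and $x_3$ are exchangeable. So the measure of the $D$-ball of radius $\epsilon$ around a uniform time has the law of $V_\epsilon(Z)$. If some ball of radius $\epsilon/2$ has measure at least $\epsilon^{4-\delta}$, then so does the ball of radius $\epsilon$ around each of its points. By Markov's inequality and the Borel--Cantelli lemma, almost surely all $D$-balls of small radius $\epsilon$ have measure at most $C\epsilon^{4-\delta}$.

Let $D(s,t)<\epsilon$ with $\epsilon$ small. Cut the contour into equal cells of length about $\epsilon^{4+\delta}$. By H\"older continuity of $Z$, each has $D^*$-diameter at most $\epsilon$. Take a geodesic of $\mM$ from $c_{\lfloor Es\rfloor}$ to $c_{\lfloor Et\rfloor}$. For large $N$, the cells containing corners of its vertices lie in the $D$-ball of radius $3\epsilon$ around $s$. So there are at most $C\epsilon^{-2\delta}$ of them. Along the geodesic we pass from cell to cell through a common vertex or an edge, and each such passage has $D^*$-length $o(1)$. Removing repetitions from the sequence of cells gives $D^*(s,t)\le C\epsilon^{1-2\delta}$. As $\delta$ was arbitrary, this proves the bound, and with it Theorem~\ref{te:non}.
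\end{proof}

\end{document}
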